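\documentclass[12pt]{amsart}
\usepackage{amssymb, latexsym, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title[Essential Massey products of every length]{Essential Massey products of every length greater than three in Galois cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

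\begin{abstract}
Let $n\geq 5$ and let $p>n^5$ be a prime. We construct a function field $F$ over $\C$ and classes $\chi_1,\dots,\chi_n\in H^1(G_F,\Z/p\Z)$ whose Massey product is defined and does not contain zero, even after a field extension of degree prime to $p$. Together with the recent fourfold examples of Min\'a\v{c}, T\^an and Tho, this shows that the Massey vanishing conjecture fails in every length $n\geq4$. The proof rests on a lemma about centralizers of nilpotent matrices and on a Stokes formula modulo $p$ for ramified unipotent coverings of a closed manifold.
\end{abstract}

\maketitle

\section{Introduction}

For a prime $p$ and a field $F$ with absolute Galois group $G_F$, write $H^i(F)=H^i(G_F,\Z/p\Z)$. The Massey product of $n\geq 3$ classes $\chi_1,\dots,\chi_n\in H^1(F)$ is a subset
$$\langle \chi_1,\dots,\chi_n\rangle\subseteq H^2(F).$$
It is \textbf{defined} if it is not empty, and \textbf{essential} if it is defined and zero is not among its elements. The Massey vanishing conjecture of Min\'a\v{c} and T\^an \cite{MT1}, \cite{MT2} asserts that it is never essential.

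For $n=3$ the conjecture is a theorem. After the work of Hopkins and Wickelgren \cite{HW} and of Min\'a\v{c} and T\^an \cite{MT1} for $p=2$, it was proved for all $p$ in \cite{Mat1}, \cite{EM}, \cite{MT2}, and Matzri \cite{Mat2} extended it to certain triple products of symbols of higher degree. Merkurjev and Scavia \cite{MS1} proved the case $n=4$, $p=2$. For all $n$ and $p$, the conjecture holds over number fields by Harpaz and Wittenberg \cite{HaW}. It also holds over fields which contain a primitive $p$-th root of unity and have finitely many $p$-th power classes, by Quadrelli \cite{Qua} and Pstragowski \cite{Pst}. In the other direction, Min\'a\v{c}, T\^an and Tho \cite{MTT} have recently found essential products $\langle a,b,c,a\rangle$ for every odd $p$. They point out that such an example cannot be lengthened by adding entries, since in a defined product all shorter consecutive products contain zero, and they ask for which $n$, $p$ and $F$ the conjecture holds. In particular, their result leaves open the possibility that it holds for all sufficiently long products.

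Here we show that it fails in every length other than three.

\medskip
\noindent\textbf{Theorem \ref{main}.}\emph{ Let $n\geq5$ and let $p>n^5$ be a prime. There are a finitely generated extension $F/\C$ of transcendence degree $\binom{n+1}{2}-2$ and classes $\chi_1,\dots,\chi_n\in H^1(F)$ such that $\langle\chi_1,\dots,\chi_n\rangle$ is essential over $F$ and over every finite extension of $F$ of degree prime to $p$.}
\medskip

The method needs $p$ to be large compared with $n$. It says nothing about the primes $p\leq n^5$, and in particular nothing about $p=2$.

The difficulty with long products is that a second defining system may differ from a given one in all of its free entries. The argument of \cite{MTT} reduces a fourfold product to a single cup product and counts multiplicities in a resultant. We do not compare defining systems entry by entry. A defining system with value zero is a ramified unipotent covering of a model of $F$. We pull it back to a closed manifold lying over a nilmanifold, and compute an integral modulo $p$ in two ways. The only fact we use about the ramification is that inertia is central in the local monodromy group.

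The paper is arranged as follows. Section \ref{S2} fixes notation, and Section \ref{S3} constructs the field and the manifold. In Section \ref{S4} we prove Lemma \ref{row}, which gives linear equations for the centralizer of a space of nilpotent matrices, and we deduce that certain Lie algebra cochains are \emph{good}. In Section \ref{S5} we prove Theorem \ref{stokes}, a Stokes formula for good cochains to which ramification contributes only through the last two diagonals. In Section \ref{S6} we combine the two and prove Theorem \ref{main} for $n\geq6$, as well as the following consequence.

\medskip
\noindent\textbf{Corollary \ref{closed}.}\emph{ Let $n\geq5$ and let $p>n^5$ be a prime. Essential $n$-fold Massey products modulo $p$ exist over a field containing $\C$ whose absolute Galois group is a pro-$p$ group, and over a finitely generated extension of $\Q$.}
\medskip

Section \ref{S7} supplies one additional step needed for $n=5$.

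Several ingredients come from earlier work. Severi--Brauer varieties are used to produce examples of Massey products in \cite{MS2} and \cite{MTT}, and conjugation of unitriangular matrices plays a central role in \cite{HaW}. The cocycles $\tau_i$ of Section \ref{S6} are among those of Kostant \cite{Kos}. Connections with polynomial coefficients on simplices, and transgression over families of connections, are used as in \cite{Dup} and \cite{Bot}. That polynomial forms of bounded degree can be used away from characteristic zero goes back to \cite{Car} and \cite{CP}.

\section{Notations and conventions}\label{S2}

Throughout, $n\geq 5$ and $p>n^5$.
\begin{itemize}
\item $\fn$ is the associative algebra of strictly upper triangular matrices of size $n+1$, also regarded as a Lie algebra. Its standard basis is $E_{kl}$, the dual basis is $x_{kl}$, and $a_k=x_{k,k+1}$. The power $\fn^r$ is spanned by the $E_{kl}$ with $l-k\geq r$. Coefficients are in $\Fp$ unless another ring is indicated.
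\item $\bar\fn=\fn/\langle E_{1,n+1}\rangle$ and $\fg=\fn/\langle E_{1,n+1},E_{2,n+1}\rangle$. We put $e=\dim\fg=\binom{n+1}{2}-2$.
\item $\fl$ is the fibre product of $\fn$ and $\fg$ over $\fn/\fn^2=\fg/\fg^2$. We identify $N\in\fn^2$ with $(N,0)\in\fl$.
\item $U=1+\fn$, $\bar U=1+\bar\fn$, $G=1+\fg$ and $L=1+\fl$ are the corresponding finite $p$-groups. Groups act on torsors from the left.
\item $\Lambda\fn^*$ is the exterior algebra with the differential $dx_{kl}=-\sum_h x_{kh}\wedge x_{hl}$, and similarly for $\fg$ and $\fl$. Contraction with $Y$ is denoted $\iota_Y$.
\item Both $\Lambda\fn^*$ and $\Lambda\fg^*$ are differential subalgebras of $\Lambda\fl^*$, and they have the forms $a_k$ in common. In $\Lambda\fl^*$ the symbol $x_{kl}$ always refers to the factor $\fn$. For $N\in\fn^2$, the contraction $\iota_N$ kills $\Lambda\fg^*$.
\item $\vol\in\Lambda^e\fg^*$ is the product of the standard coordinates of $\fg$. For $z=Z_1\wedge\dots\wedge Z_q\in\Lambda^q\fg$ we put $z^\sharp=\iota_{Z_1}\cdots\iota_{Z_q}\vol$.
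\item $\Sigma=E_{2,n}\wedge E_{n,n+1}\in\Lambda^2\fg$. Its two factors commute in $\fg$.
\end{itemize}

We shall use two standard facts. If $a_k$ vanishes on all the $Z_i$, then $a_k\wedge z^\sharp=0$. Hence $z^\sharp$ is divisible by the product of all such $a_k$, and
\begin{equation}\label{letter}
a_k\wedge(E_{k,k+1}\wedge z)^\sharp=z^\sharp .
\end{equation}
If the $Z_i$ commute with each other and $Y\in\fg$, then Cartan's formula and the invariance of $\vol$ give
\begin{equation}\label{cartan}
d(z^\sharp)=0,\qquad d\big((Y\wedge z)^\sharp\big)=(\ad_Y z)^\sharp ,
\end{equation}
where $\ad_Y$ acts on $\Lambda\fg$ as a derivation.

\section{Massey products and ramified coverings}\label{S3}

We use Massey products only through the following theorem. Sign conventions do not matter in it, because one can conjugate by diagonal matrices.

\begin{thm}[Dwyer \cite{Dwy}]\label{dwyer}
The product $\langle\chi_1,\dots,\chi_n\rangle$ is defined if and only if there is a continuous homomorphism $G_F\to\bar U$ with superdiagonal $(\chi_1,\dots,\chi_n)$. It contains zero if and only if there is a continuous homomorphism $G_F\to U$ with this superdiagonal.
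\end{thm}

Let $\Gamma=1+\fg(\Z)$ and $B=\Gamma\backslash(1+\fg(\R))$. This is a closed oriented aspherical manifold of dimension $e$, on which the left invariant form $\vol$ has integral $1$. The universal covering and the reduction $\Gamma\to G$ define a $G$-torsor $P_B$ over $B$.

\begin{prop}\label{variety}
There are a smooth irreducible quasi-projective complex variety $X$ of dimension $e$, a $G$-torsor $P\to X$ and a continuous map $f:B\to X(\C)$ such that $f^*P\cong P_B$, and such that $P$ lifts to a $\bar U$-torsor over a dense Zariski open subset of $X$.
\end{prop}

\begin{proof}
The kernel of $\bar U\to G$ is generated by the central element $\mu=1+E_{2,n+1}$. Let $W_0$ be a sum of copies of the regular representation of $G$, so large that the complement of the free locus $W_0^\circ$ has codimension greater than $e$. Let $W_1$ be a representation of $\bar U$ of dimension greater than $e$ on which $\mu$ acts by $\exp(2\pi i/p)$. Put
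$$P'=W_0^\circ\times\mathbb{P}(W_1),\qquad X'=G\backslash P' .$$
The group $\bar U$ acts freely on $W_0^\circ\times(W_1\setminus 0)$, and the quotient is a $\mathbb{G}_m$-torsor over $X'$. A rational section of it lifts $P'$ to a $\bar U$-torsor over a dense open subset of $X'$.

A general section of the flat bundle over $B$ with fibre $W_0$ gives a $\Gamma$-equivariant map $1+\fg(\R)\to W_0^\circ$. Next, let $(1+\bar\fn(\Z))\times\R$ act on $(1+\bar\fn(\R))\times W_1$ by
$$(\gamma,t)(y,w)=\big(\gamma y(1+tE_{2,n+1}),\ \exp(2\pi it/p)\,\gamma w\big).$$
The stabilizer of $y$ is generated by $(1-E_{2,n+1},1)$, which acts trivially on $W_1$. So the quotient is a complex vector bundle over $B$ of rank greater than $e$. A nowhere vanishing section gives a $\Gamma$-equivariant map $1+\fg(\R)\to\mathbb{P}(W_1)$. The two maps together define $B\to X'(\C)$, along which $P'$ pulls back to $P_B$.

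It remains to lower the dimension. If $Y$ is a smooth connected quasi-projective variety of dimension $m$ and $H$ is a general hyperplane, the pair $(Y,Y\cap H)$ is $(m-1)$-connected \cite[Part II, 1.2]{GM}. Hence our map is homotopic to a map into a general linear section $X\subset X'$ of dimension $e$. This section is smooth and irreducible, and it meets the open set above.
\end{proof}

From now on $F=\C(X)$, and $\chi_1,\dots,\chi_n\in H^1(F)$ are the superdiagonal entries of the homomorphism $G_F\to G$ given by $P$. By Theorem \ref{dwyer}, their Massey product is defined over $F$ and over all of its extensions. We make the following assumption, and we shall derive a contradiction from it.

\medskip
\noindent$(*)$ \emph{The product $\langle\chi_1,\dots,\chi_n\rangle$ contains zero over a finite extension $F'/F$ of degree prime to $p$.}

\begin{prop}\label{manifold}
Assume $(*)$. There are a closed oriented smooth manifold $M$ of dimension $e$, a map $M\to B$ of degree prime to $p$, finitely many connected closed cooriented submanifolds $D_t\subset M$ of codimension two with normal crossings, and an $L$-torsor over $M\setminus\bigcup D_t$ whose associated $G$-torsor is the pullback of $P_B$.
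\end{prop}

\begin{proof}
Theorem \ref{dwyer} gives a $U$-torsor over $F'$ with the same superdiagonal as $P$. Together they form an $L$-torsor over $F'$. By resolution of singularities, there are a smooth variety $\tilde X$ with function field $F'$, a proper map $\tilde X\to X$, and a simple normal crossings divisor on $\tilde X$ outside which this torsor is unramified. Replace $f$ by a smooth map which is transverse to $\tilde X\to X$ and to its restrictions to all intersections of components of the divisor, and whose image meets the open set over which $\tilde X\to X$ is finite \'etale. Take $M=B\times_X\tilde X$, and let the $D_t$ be the connected components of the preimages of the components of the divisor. The degree of $M\to B$ is $[F':F]$.
\end{proof}

The monodromy around $D_t$ is trivial in $G$, so it has the form $\exp N$ with $N\in\fn^2$, well defined up to conjugation. We call $t$ \emph{deep} if
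$$N\in\fn^{n-1}=\langle E_{1,n},E_{2,n+1},E_{1,n+1}\rangle,$$
and \emph{ordinary} otherwise. For deep $t$ the entry $\nu_t=N_{2,n+1}$ is invariant under conjugation.

\section{A lemma on centralizers of nilpotent matrices}\label{S4}

In this section the coefficients are in $\Fpbar$. Given a subspace $T\subseteq\fn^2$, we write $\fc$ for its centralizer in $\fn$. A \emph{relation} is a linear form on $\fn$ which vanishes on $\fc$. Thus every entry of $NY-YN$ with $N\in T$, viewed as a function of $Y$, is a relation.

\begin{defn}\label{good}
Let $m\geq1$, let $N_1,\dots,N_m\in\fn^2\setminus\fn^{n-1}$ commute with each other, and let $T$ be their span. A form $\psi\in\Lambda\fn^*$ is \emph{good at} $(N_1,\dots,N_m)$ if $\iota_{N_1}\cdots\iota_{N_m}\psi$ restricts to zero on $\fc+W$ for every subspace $W\subseteq\fn$ of dimension at most $m-1$. It is \emph{good} if it is good at all such tuples.
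\end{defn}

This condition is linear in $\psi$. Suppose that $\psi$ is the product of a basis of a subspace $\Psi\subseteq\fn^*$. If the images of the $N_i$ in $\Psi^*$ are linearly dependent, the contraction is zero. If $\Psi$ contains $m$ independent relations, then a nonzero element of $\Psi$ vanishes on $\fc+W$. In that case $\psi$ vanishes on $\fc+W$, and so does its contraction, since $N_i\in\fc$. Therefore:
\begin{equation}\label{criterion}
\parbox{0.82\textwidth}{\emph{to prove that $\psi$ is good at a tuple, we may assume that $\dim T=m$ and that $T\to\Psi^*$ is injective, and it suffices to find $m$ independent relations in $\Psi$.}}
\end{equation}

Fix $i\geq2$ and $j$ with $i+2\leq j\leq n$. Put $R=\langle x_{i,i+1},\dots,x_{i,j-1}\rangle$. Note that $a_i\in R$, and that the other $a_k$ are linearly independent modulo $R$. The \emph{pivot} of a matrix $N$ with nonzero $i$-th row is the least $l$ such that $N_{il}\neq0$.

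\begin{lem}\label{row}
Let $T\subseteq\fn^2$ be a subspace of dimension $m\geq1$ on which the map $N\mapsto(N_{i,i+2},\dots,N_{ij})$ is injective. Then:
\begin{enumerate}
\item If $l$ is the pivot of an element of $T$, there is a relation in $a_l+R$.
\item The space $R+\langle a_1,\dots,a_j\rangle$ contains $m+1$ independent relations.
\item So does the space $R+\langle a_k: k\leq j,\ k\neq i+1\rangle$, unless $i=2$ and $T$ is spanned by a single matrix $N$ with $N_{13}\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
For $N\in T$, $Y\in\fc$ and $l\leq j+1$ we have
\begin{equation}\label{rowi}
(NY)_{il}=(YN)_{il}=\sum_{k=i+1}^{l-2}N_{kl}\,x_{ik}(Y),
\end{equation}
and the right hand side is a form in $R$. If $N$ has pivot $l$, then $(NY)_{i,l+1}=N_{il}\,a_l(Y)$. This proves (1). The elements of $T$ have exactly $m$ different pivots, all between $i+2$ and $j$, so we have $m$ independent relations.

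To find one more, fix a nonzero $N\in T$, with pivot $l$. For $l'\leq l$ we have $(NY)_{il'}=0$. If $N_{kl'}\neq0$ for some $k>i$ and $l'\leq l$, then \eqref{rowi} gives a nonzero relation in $R$, as required. Otherwise, for $l'\leq l$,
$$(NY)_{i-1,l'}=(YN)_{i-1,l'}=\delta_{ll'}N_{il}\,a_{i-1}(Y).$$
Choose $N'\in T$ such that the row vector
$$w=(\text{row $i-1$ of }N)-(\text{row $i$ of }N')$$
vanishes in all $m$ pivot columns. By \eqref{rowi} for $N'$, the form
$$Y\mapsto (wY)_{l'}-\delta_{ll'}N_{il}\,a_{i-1}(Y)$$
is congruent modulo $R$ to a relation, for every $l'\leq l$. If $w_h=0$ for all $h<l$, take $l'=l$ to get a relation in $a_{i-1}+R$. If not, let $h<l$ be the least index with $w_h\neq0$, and take $l'=h+1$ to get a relation in $a_h+\langle a_{i-1}\rangle+R$. Here $h\geq i+1$ is not a pivot. In each case the new relation is independent of the previous ones. This proves (2).

Since $w_{i+1}=N_{i-1,i+1}$, the form $a_{i+1}$ occurs in these relations only if $N_{i-1,i+1}\neq0$. This can be avoided by the choice of $N$, unless $T=\langle N\rangle$ and $N_{i-1,i+1}\neq0$. In that case, if $i\geq3$, the entry $(i-2,i+1)$ of $NY-YN$ supplies the additional relation $N_{i-2,i}\,a_i-N_{i-1,i+1}\,a_{i-2}$. This proves (3).
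\end{proof}

Put $r=j-i-1$, and define $\omega_0,\dots,\omega_r\in\Lambda^r\fn^*$ by
\begin{equation}\label{omega}
\bigwedge_{l=i+2}^{j}(x_{il}+c\,x_{i+1,l})=\sum_{q=0}^r c^q\,\omega_q .
\end{equation}
Write $\alpha(k)$, respectively $\alpha(k,l)$, for the product $a_1\wedge\dots\wedge a_j$ with the factor $a_k$, respectively the factors $a_k$ and $a_l$, omitted.

\begin{prop}\label{goodforms}
The following forms are good.
\begin{enumerate}
\item $\alpha(i)\wedge\omega_q$, for all $q$.
\item $\alpha(i,i+1)\wedge\omega_q$, for all $q$, if $i\geq3$.
\item $\alpha(2,3)\wedge\omega_{r-1}$ and $\alpha(3,4)\wedge\omega_{r-1}$, if $i=2$ and $j\geq5$.
\item $a_1\wedge\dots\wedge a_{n-1}\wedge x_{24}\wedge\dots\wedge x_{2,n-1}\wedge x_{2,n+1}$.
\end{enumerate}
\end{prop}

\begin{proof}
Conjugation by $1+cE_{i,i+1}$ fixes every $a_k$ and pulls $\omega_0$ back to the form \eqref{omega}. It also preserves the entries $N_{k,k+2}$ of every $N\in\fn^2$. Let $\alpha$ be a product of some of the $a_k$. If $\alpha\wedge\omega_0$ is good at a set of tuples which is stable under conjugation, then by varying $c$ we see that every $\alpha\wedge\omega_q$ is good at these tuples.

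The space $\Psi$ attached to $\alpha(i)\wedge\omega_0$ meets the space in Lemma \ref{row}(2) in a hyperplane. Thus (1) follows from \eqref{criterion}. In the same way, Lemma \ref{row}(3) proves (2). It also proves (3) at all tuples except those consisting of one matrix $N$ with $N_{13}\neq0$.

Consider such an $N$. Here $W=0$. The entries $(1,4)$, $(2,5)$, $(3,6)$ and $(1,5)$ of $NY=YN$ give, on $\fc$,
\begin{gather}
N_{13}a_3=N_{24}a_1,\qquad N_{24}a_4=N_{35}a_2,\qquad N_{35}a_5=N_{46}a_3,\label{three}\\
N_{13}x_{35}+N_{14}a_4=N_{25}a_1+N_{35}x_{13}.\notag
\end{gather}
So $a_3\in\langle a_1\rangle$ on $\fc$. If $N_{35}\neq0$, then $a_1\wedge a_5$ vanishes on $\fc$, and it divides both forms in (3). Suppose $N_{35}=0$. Then $x_{35}\in\langle a_1,a_4\rangle$ on $\fc$. As $r\geq2$, every monomial of $\omega_{r-1}$ contains $x_{34}=a_3$ or $x_{35}$. Hence $\alpha(2,3)\wedge\omega_{r-1}$ vanishes on $\fc$. If $N_{24}\neq0$, then $a_4=0$ on $\fc$, so $\alpha(3,4)\wedge\omega_{r-1}$ vanishes on $\fc$ as well. Finally, $\alpha(3,4)\wedge\omega_0$ is good at every single $N$ with $N_{24}=0$, by \eqref{criterion} and Lemma \ref{row}(1), because the pivot is at least $5$. Therefore so is $\alpha(3,4)\wedge\omega_{r-1}$. This proves (3).

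For (4) we again use \eqref{criterion}. The kernel of $N\mapsto(N_{24},\dots,N_{2,n-1})$ on $T$ has dimension at most one. Let $T_0$ be a complement to it. If $T_0\neq0$, Lemma \ref{row}(2) for $T_0$, with $i=2$ and $j=n-1$, gives $\dim T_0+1\geq m$ independent relations in $\Psi$. Otherwise $T=\langle N\rangle$, with $N\in\fn^s\setminus\fn^{s+1}$ and $2\leq s\leq n-2$. Put $b_k=N_{k,k+s}$. The entries $(k,k+s+1)$ give the relations
$$b_k\,a_{k+s}-b_{k+1}\,a_k\qquad(1\leq k\leq n-s).$$
Those with $k<n-s$ lie in $\Psi$, and one of them is nonzero unless $b_1=\dots=b_{n-s}=0$. In the latter case $b_{n-s+1}\neq0$, and $k=n-s$ gives the relation $a_{n-s}\in\Psi$.
\end{proof}

\section{A Stokes formula modulo $p$}\label{S5}

Let $\cB\subset\Lambda\fl^*$ be the differential graded subalgebra generated by $\fg^*$ and by the $x_{kl}$ with $k\geq2$. Let $\iota$ be contraction with $(E_{2,n+1},0)\in\fl$. We call an element of $\cB$ \emph{admissible} if it is a sum of forms $\psi\wedge\zeta$ with $\psi\in\Lambda\fn^*$ good and $\zeta\in\Lambda\fg^*$. The constant $1$ is good, so $\Lambda\fg^*$ consists of admissible forms.

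\begin{thm}\label{stokes}
Assume $(*)$. There are linear maps $I:\cB^e\to\Fp$ and $I':\cB^{e-2}\to\Fp$ such that:
\begin{enumerate}
\item $I(d\eta)=-I'(\iota\eta)$ for every admissible $\eta\in\cB^{e-1}$;
\item $I'(d\eta)=0$ for every admissible $\eta\in\cB^{e-3}$ with $\iota\eta=0$;
\item $I(\vol)\neq0$;
\item $I'(\Sigma^\sharp)=0$.
\end{enumerate}
\end{thm}

The proof occupies the rest of this section. We use the data of Proposition \ref{manifold}.

\subsection{A connection with curvature along the branch locus}
Cover $M$ by charts in which the $D_t$ are coordinate hyperplanes of $\C^k\times\R^l$. The complement of the $D_t$ in such a chart has a free abelian fundamental group, generated by the meridians. Choose a smooth triangulation $K$ of $M$, in general position with respect to the $D_t$, and fine with respect to this cover. In particular no edge meets a $D_t$. Let $K_t$ be the subcomplex formed by the simplices meeting $D_t$ and their faces. Let $\kappa_t$ be the alternating integral $2$-cocycle given by intersection numbers with $D_t$. It vanishes on every simplex which is not in $K_t$.

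Choose a point $P_v$ of the $L$-torsor over each vertex $v$. The lift of the edge $vw$ starting at $P_v$ ends at $c_{vw}P_w$, for some $c_{vw}\in L$. We make these choices so that the $G$-components of the $c_{vw}$ are the reductions of a $\Gamma$-valued cocycle $\tilde c_{vw}$ describing $M\to B$. For a vertex $v$ of $K_t$, let $\exp N_t(v)$ be the monodromy at $P_v$ of the local meridian of $D_t$. The matrices $N_t(v)$ defined at a given vertex commute with each other. Moreover
\begin{equation}\label{holonomy}
N_t(v)c_{vw}=c_{vw}N_t(w),\qquad c_{uv}c_{vw}c_{wu}=\exp\sum_t\kappa_t(u,v,w)N_t(u),
\end{equation}
for the edges of $K_t$ and the triangles of $K$ respectively.

By a \emph{form} on a subcomplex we mean a family of polynomial differential forms over $\Fp$ in the barycentric coordinates $\lambda_v$, one on each simplex, compatible with restriction to faces. On a simplex having $v$ and $w$ among its vertices, put
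\begin{align*}
\ell_t(v,w)&=-\sum_y\kappa_t(y,v,w)\lambda_y, & h_{vw}&=\exp\Big(\sum_t\ell_t(v,w)N_t(v)\Big)c_{vw},\\
\beta_t(v)&=\sum_{y,y'}\kappa_t(v,y,y')\lambda_y\,d\lambda_{y'}, & \theta_v&=\sum_t\beta_t(v)N_t(v).
\end{align*}
The cocycle condition for $\kappa_t$ gives
$$\ell_t(u,v)+\ell_t(v,w)+\ell_t(w,u)=-\kappa_t(u,v,w),\qquad\beta_t(w)-\beta_t(v)=d\ell_t(v,w).$$
With \eqref{holonomy} this yields
$$h_{uv}h_{vw}=h_{uw},\qquad\theta_w=h_{vw}^{-1}dh_{vw}+h_{vw}^{-1}\theta_vh_{vw}.$$
Also $u_t=d\beta_t(v)$ is independent of $v$. It is a closed $2$-form on $K$ which vanishes on every simplex not in $K_t$.

A \emph{gauge} on a subcomplex is a family $g$ of polynomial functions $g_v$ with values in $1+\fl$, one for each simplex and each vertex $v$ of that simplex, compatible with faces and satisfying $g_v=h_{vw}g_w$. A \emph{$k$-cube} is a gauge depending polynomially on further variables $s_1,\dots,s_k$. Affine combinations of gauges are gauges. Two gauges differ by right multiplication by a function with values in $1+\fl$. For a cube $g$, the expressions
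$$\theta^g=g_v^{-1}dg_v+g_v^{-1}\theta_vg_v,\qquad N_t^g=g_v^{-1}N_t(v)g_v$$
do not depend on $v$. Here $d$ also acts on the variables $s_i$, and $N_t^g$ is defined over $K_t$. We have
\begin{equation}\label{curvature}
d\theta^g+\theta^g\wedge\theta^g=\sum_tu_tN_t^g,\qquad dN_t^g+[\theta^g,N_t^g]=0,\qquad[N_t^g,N_{t'}^g]=0 .
\end{equation}
In particular the $\fg$-component of $\theta^g$ is flat. If $N_t^g$ is constant, then $\theta^g$ takes values in its centralizer.

For any elements $b_w\in L$, the formula $g_v=\sum_w\lambda_wh_{vw}b_w$ defines a gauge. Let $g^\emptyset$ be the gauge on $K$ with all $b_w=1$. For a nonempty set $J$ of indices put $K_J=\bigcap_{t\in J}K_t$. We always work on each connected component of $K_J$ separately. By \eqref{holonomy}, we can choose the $b_w$ on such a component so that $b_w^{-1}N_t(w)b_w$ is independent of $w$ for all $t\in J$. This gives a gauge $g^J$ on $K_J$ for which the $N_t^{g^J}$ with $t\in J$ are constant.

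\subsection{Adapted chains}
Order the ordinary indices. For the rest of this section, $J=\{t_1<\dots<t_m\}$ denotes a set of ordinary indices with $m\leq e/2$, and $J_k=J\setminus\{t_k\}$. We use chains of cubes on $K_J$, with the usual boundary operator, modulo the cubes which are independent of one of their variables. Straight line contraction to a fixed gauge shows that the reduced homology of this complex is zero.

Call a cube $g$ on $K_J$ \emph{adapted} if, for some nonempty $J'\subseteq J$, it can be written as $g=g'y$, where
\begin{itemize}
\item $g'$ is a cube for which the $N_t^{g'}$ with $t\in J'$ are constant, and
\item $y\in1+\fl(\Fp[s_1,s_2,\dots])$ involves at most $|J'|-1$ of the variables.
\end{itemize}
A chain is adapted if it is a combination of adapted cubes. Restriction from $K_{J_k}$ to $K_J$ preserves this property.

\begin{lem}\label{chains}
There are $m$-chains $C_J$ on $K_J$, with $C_\emptyset=g^\emptyset$, such that for $m\geq 1$ the chain
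$$A_J=(-1)^m\partial C_J+\sum_{k=1}^m(-1)^kC_{J_k}$$
is adapted. Moreover $A_{\{t\}}=-g^{\{t\}}$, and all cubes which occur have degree at most $n$ in the $\lambda_v$ and degree at most one in each $s_i$.
\end{lem}

\begin{proof}
We use induction on $m$. For $m=1$ we take the segment joining $g^\emptyset$ to $g^J$. Let $m\geq2$ and put $C'=\sum_k(-1)^kC_{J_k}$. Then
$$\partial C'=(-1)^{m-1}\sum_k(-1)^kA_{J_k}$$
is an adapted reduced cycle of dimension $m-2$. It is enough to show that it bounds an adapted chain $A_J$. Indeed $A_J-C'$ is then a cycle, hence a boundary, and this defines $C_J$.

Fix a vertex $o$ of the component of $K_J$ under consideration. Write a cube as $g=g^Jb$, and let $b(o)\in1+\fl(\Fp[s])$ be the value of $b$ at $o$. With a new variable $s_0$, put
$$Hg=g^J\big((1-s_0)b+s_0b(o)\big).$$
This commutes with taking faces, so it is a chain homotopy from $g$ to $g^Jb(o)$.

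We claim that $H$ preserves adapted cubes. If $g=g'y$ is as above, then $Hg=(Hg')y$. Write $g'=g^Jb'$. For $t\in J'$ we have $N_t^{g^J}b'=b'N_t^{g'}$. This is a linear equation in $b'$ with constant coefficients, so it also holds for $(1-s_0)b'+s_0b'(o)$. Hence $N_t^{Hg'}$ is constant, which proves the claim.

Thus, up to the boundary of an adapted chain, $\partial C'$ is a reduced cycle of $(m-2)$-cubes of the form $g^Jy$ with $y\in1+\fl(\Fp[s])$. Straight line contraction to $g^J$ fills it by $(m-1)$-cubes of the same form. These are adapted, with $J'=J$.

The bounds on degrees hold for $g^\emptyset$ and $g^J$, since $h_{vw}$ has degree at most $n/2$. They are preserved by all the operations used.
\end{proof}

\subsection{Integration}
Adjoin to the algebra of forms anticommuting variables $\varphi_t$ of degree one, for ordinary $t$, with $d\varphi_t=-u_t$. On each simplex put $\Theta^g=\theta^g+\sum\varphi_tN_t^g$, summing over the ordinary $t$ for which the simplex lies in $K_t$. By \eqref{curvature}, the curvature of $\Theta^g$ is $\sum_{t\text{ deep}}u_tN_t^g$. For deep $t$, contraction with $N_t^g$ acts on $\cB$ as $\nu_t\iota$. So if we put
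$$u=\sum_{t\text{ deep}}\nu_tu_t,$$
then substitution of $\Theta^g$ for the coordinates gives, for $\eta\in\cB$,
$$(d\eta)(\Theta^g)=d\big(\eta(\Theta^g)\big)-u\wedge(\iota\eta)(\Theta^g).$$
Write $\eta(\Theta^g)=\sum_J\varphi_{t_1}\cdots\varphi_{t_m}\eta_J^g$. Thus
$$\eta_J^g=\pm\big(\iota_{N^g_{t_1}}\cdots\iota_{N^g_{t_m}}\eta\big)(\theta^g),$$
which is defined over $K_J$. Comparing coefficients, we get
\begin{equation}\label{descent}
(d\eta)_J=(-1)^md(\eta_J)-u\wedge(\iota\eta)_J+\sum_{t\notin J}(-1)^{k(t)}u_t\wedge\eta_{J\cup\{t\}},
\end{equation}
where $t$ runs over ordinary indices and $k(t)$ is its position in $J\cup\{t\}$.

\begin{lem}\label{vanish}
If $\eta$ is admissible and $g$ is an adapted cube on $K_J$, then $\eta_J^g=0$.
\end{lem}

\begin{proof}
We may take $\eta=\psi\wedge\zeta$ with $\psi$ good and $\zeta\in\Lambda\fg^*$. Write $g=g'y$ as in the definition, so that
$$\theta^g=y^{-1}\theta^{g'}y+y^{-1}dy .$$
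It suffices to prove the vanishing at each $\Fpbar$-point $(\lambda,s)$. At such a point, let $\fc$ be the centralizer in $\fn$ of the $N_t^g$ with $t\in J'$. It contains all $N^g_t$ with $t\in J$. The $\fn$-component of $y^{-1}\theta^{g'}y$ takes values in $\fc$. The $\fn$-component of $y^{-1}dy$ takes values in a subspace $W$ of dimension at most $|J'|-1$. The contractions act only on $\psi$, so the assertion follows from Definition \ref{good}.
\end{proof}

We integrate polynomial forms over simplices and unit cubes by the usual rational formulas. If the coefficients have degree at most $\delta$, these formulas involve only division by positive integers not exceeding $\delta+e$. For the cubes of Lemma \ref{chains}, the coefficients of $\theta^g$ and $N_t^g$ have degree at most $n(n+e/2)$, because $\fl^{n+1}=0$. We only substitute them into cochains of degree at most $e$, and the $u_t$ have constant coefficients. So we may take $\delta=en(n+e/2)$, and
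$$\delta+e\leq\frac{n^3(n+1)(n+5)}{8}+e<n^5<p .$$
Hence all the integrals below make sense in $\Fp$, and Stokes' theorem holds for them by reduction from $\Z_{(p)}$. In particular $\int_M$ vanishes on the exact forms which occur. Integration over the variables of an $m$-chain $C$, with the $ds_i$ written first, satisfies $\int_Cd=\int_{\partial C}+(-1)^md\int_C$.

Put $u_J=u_{t_1}\wedge\dots\wedge u_{t_m}$; products of more than $e/2$ such factors are zero. For $\eta\in\cB$ define
$$\Phi(\eta)=\sum_Ju_J\wedge\int_{C_J}\eta_J .$$
Each term extends by zero from $K_J$ to $K$, so $\Phi(\eta)$ is a form on $K$ of the same degree as $\eta$. Integrate \eqref{descent} over $C_J$, multiply by $u_J$ and sum over $J$. The result is
\begin{equation}\label{key}
\Phi(d\eta)=d\Phi(\eta)-u\wedge\Phi(\iota\eta)+\sum_{J\neq\emptyset}u_J\wedge\int_{A_J}\eta_J .
\end{equation}

\begin{proof}[Proof of Theorem \ref{stokes}]
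Define
$$I(\eta)=\int_M\Phi(\eta),\qquad I'(\eta)=\int_Mu\wedge\Phi(\eta).$$
For admissible $\eta$ the last sum in \eqref{key} is zero, by Lemma \ref{vanish}. Since $u$ is closed, this gives (1) and (2).

For $\zeta\in\Lambda\fg^*$ we have $\zeta_J=0$ whenever $J\neq\emptyset$. So $\Phi(\zeta)=\zeta(\theta^{g^\emptyset})$. The functions $\sum_w\lambda_w\tilde c_{vw}$ define a piecewise smooth map $M\to B$. It is homotopic to the given map, because $B$ is aspherical. The pullback of $\vol$ along it has integer coefficients, and its reduction modulo $p$ is $\Phi(\vol)$. Thus $I(\vol)$ is the degree of $M\to B$ modulo $p$, which proves (3).

For (4), put $\Sigma'=E_{24}\wedge E_{4,n+1}$. Then
$$\ad_{E_{4,n}}(E_{24}\wedge E_{n,n+1})=\Sigma'-\Sigma ,$$
so $I'(\Sigma^\sharp)=I'(\Sigma'^\sharp)$ by \eqref{cartan} and (2). The form $\zeta=\Sigma'^\sharp$ is closed and divisible by $a_1\wedge a_n$. Let $t$ be deep with $\nu_t\neq0$, put $g=g^{\{t\}}$, and let $N$ be the constant matrix $N^g_t$. The corner entry of $NY=YN$ reads
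$$N_{1,n}\,a_n(Y)=\nu_t\,a_1(Y).$$
Hence $\zeta(\theta^g)=0$. Integration along the segment from $g$ to $g^\emptyset$ shows that $\Phi(\zeta)$ is exact on $K_t$. Therefore $\int_Mu_t\wedge\Phi(\zeta)=0$, and summing over $t$ gives (4).
\end{proof}

\section{Applications of Lemma \ref{row} and Theorem \ref{stokes}}\label{S6}

The first application says that the values of $I$ and $I'$ on the product of the coordinates in a row are determined by their values on $\Lambda\fg^*$. This holds however long the row is.

\begin{prop}\label{rows}
Assume $(*)$. Then
\begin{equation}\label{first}
I\big(x_{24}\wedge\dots\wedge x_{2,n}\wedge(E_{24}\wedge\dots\wedge E_{2,n})^\sharp\big)=\pm I(\vol).
\end{equation}
If $n\geq6$, then also
\begin{equation}\label{second}
I'\big(x_{24}\wedge\dots\wedge x_{2,n-1}\wedge(E_{24}\wedge\dots\wedge E_{2,n-1}\wedge\Sigma)^\sharp\big)=\pm I'(\Sigma^\sharp).
\end{equation}
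\end{prop}

\begin{proof}
We treat the two statements together. Let $\omega\in\cB\cap\Lambda\fn^*$ and $z\in\Lambda\fg$ have the same degree.
\begin{itemize}
\item For \eqref{first}, put $j=n$ and $[\omega,z]=I(\omega\wedge z^\sharp)$.
\item For \eqref{second}, put $j=n-1$ and $[\omega,z]=I'(\omega\wedge(z\wedge\Sigma)^\sharp)$.
\end{itemize}
In both cases $j\geq5$. We shall only use $x_{kl}$ and $E_{kl}$ with $2\leq k<l\leq j$. These $x_{kl}$ are killed by $\iota$. In the second case these $E_{kl}$ commute with both factors of $\Sigma$, and $a_1,\dots,a_j$ vanish on those factors. To save notation, in the second case we write $z^\sharp$ for $(z\wedge\Sigma)^\sharp$ until the end of the proof. Formulas \eqref{letter} and \eqref{cartan} remain valid.

For $2\leq i\leq j$ put
$$\tau_i=x_{i,i+1}\wedge\dots\wedge x_{ij},\qquad z_i=E_{i,i+1}\wedge\dots\wedge E_{ij},$$
with $\tau_j=z_j=1$. By \eqref{letter}, we have to prove $[\tau_2,z_2]=\pm[1,1]$. We show that
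\begin{equation}\label{step}
[\tau_{i+1},z_{i+1}]=\pm[\tau_i,z_i]\qquad(2\leq i\leq j-1).
\end{equation}
For $i=j-1$ this is \eqref{letter}. Let $i\leq j-2$, and take $r$ and $\omega_q$ as in \eqref{omega}. Put
$$z'=E_{i,i+2}\wedge\dots\wedge E_{ij},\qquad\delta=\ad_{E_{i,i+1}} .$$
Then $\omega_r=\tau_{i+1}$ and $\delta^rz_{i+1}=r!\,z'$, and $[\omega_0,z']=\pm[\tau_i,z_i]$ by \eqref{letter}.

The factors $\xi_l=x_{il}+c\,x_{i+1,l}$ of \eqref{omega} satisfy
$$d\xi_l=-a_i\wedge x_{i+1,l}-\sum_{h=i+2}^{l-1}\xi_h\wedge x_{hl}.$$
It follows that
\begin{equation}\label{domega}
d\omega_q=-(q+1)\,a_i\wedge\omega_{q+1}\qquad(0\leq q<r).
\end{equation}
Let $V$ be the abelian subalgebra spanned by the $E_{il}$ and $E_{i+1,l}$ with $i+2\leq l\leq j$. For $z\in\Lambda^rV$ put $\eta=\omega_q\wedge(E_{i,i+1}\wedge z)^\sharp$. By \eqref{letter}, \eqref{cartan} and \eqref{domega},
\begin{equation}\label{deta}
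(-1)^rd\eta=\omega_q\wedge(\delta z)^\sharp-(q+1)\,\omega_{q+1}\wedge z^\sharp .
\end{equation}
So if $\eta$ is admissible, Theorem \ref{stokes} gives
\begin{equation}\label{link}
(q+1)[\omega_{q+1},z]=[\omega_q,\delta z].
\end{equation}
The form $(E_{i,i+1}\wedge z)^\sharp$ is always divisible by $\alpha(i,i+1)$. It is divisible by $\alpha(i)$ if $z$ does not involve $E_{i+1,i+2}$.

Suppose that $i\geq3$. By Proposition \ref{goodforms}(2), the equality \eqref{link} holds for all $q$ and $z$. Applying it $r$ times gives $r!\,[\omega_r,z_{i+1}]=r!\,[\omega_0,z']$, which is \eqref{step}.

Now let $i=2$, so that $r\geq 2$. By Proposition \ref{goodforms}(3), the equality \eqref{link} holds for $q=r-1$. Hence
$$r\,[\omega_r,z_3]=\sum_{l=4}^j[\omega_{r-1},w_l],$$
where $w_l$ is obtained from $z_3$ by replacing $E_{3l}$ with $E_{2l}$. We claim that the $r$ terms on the right are equal. For $l\geq5$, let $y_l$ be obtained from $z_3$ by replacing $E_{3l}$ with $E_{24}$. Then $\ad_{E_{4l}}y_l=w_4-w_l$. The form $(E_{4l}\wedge y_l)^\sharp$ is divisible by $\alpha(3,4)$, and in particular by $a_2$. So $\omega_{r-1}\wedge(E_{4l}\wedge y_l)^\sharp$ is admissible by Proposition \ref{goodforms}(3), and by \eqref{domega} and \eqref{cartan} its differential is $\pm\omega_{r-1}\wedge(w_4-w_l)^\sharp$. The claim follows from Theorem \ref{stokes}, and we obtain
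$$[\omega_r,z_3]=[\omega_{r-1},w_4].$$
None of the elements $\delta^kw_4$ involves $E_{34}$. By Proposition \ref{goodforms}(1) we may therefore apply \eqref{link} to them. Since $\delta^{r-1}w_4=(r-1)!\,z'$, we get $[\omega_{r-1},w_4]=[\omega_0,z']$. This completes the proof of \eqref{step}.
\end{proof}

The second application is the main result.

\begin{thm}\label{main}
Let $n\geq5$ and let $p>n^5$ be a prime. There are a finitely generated extension $F/\C$ of transcendence degree $\binom{n+1}{2}-2$ and classes $\chi_1,\dots,\chi_n\in H^1(F)$ such that $\langle\chi_1,\dots,\chi_n\rangle$ is essential over $F$ and over every finite extension of $F$ of degree prime to $p$.
\end{thm}

\begin{proof}
Take $F$ and the $\chi_i$ from Section \ref{S3}. The product is defined, so we only have to rule out $(*)$. Assume $(*)$. We show in Section \ref{S7} that \eqref{second} also holds for $n=5$, so we may use it for all $n\geq5$. Put
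$$\omega=x_{24}\wedge\dots\wedge x_{2,n-1},\qquad z=E_{24}\wedge\dots\wedge E_{2,n-1}\wedge E_{2,n}\wedge E_{n,n+1},$$
and
$$\eta=\omega\wedge x_{2,n+1}\wedge z^\sharp\in\cB^{e-1}.$$
The form $z^\sharp$ is divisible by $a_1\wedge\dots\wedge a_{n-1}$, so $\eta$ is admissible by Proposition \ref{goodforms}(4).

Because $E_{2,n+1}=0$ in $\fg$, the factors of $z$ commute, and $z^\sharp$ is closed. By \eqref{domega}, $d\omega$ is divisible by $a_2$, so $d\omega\wedge z^\sharp=0$. In
$$dx_{2,n+1}=-\sum_{h=3}^{n}x_{2h}\wedge x_{h,n+1},$$
every term except the one with $h=n$ is annihilated by $\omega\wedge z^\sharp$. Hence, by \eqref{letter},
$$d\eta=\pm\,\omega\wedge x_{2,n}\wedge a_n\wedge z^\sharp=\pm\,\omega\wedge x_{2,n}\wedge(E_{24}\wedge\dots\wedge E_{2,n})^\sharp .$$
On the other hand $\iota\eta=\pm\,\omega\wedge z^\sharp$. Now \eqref{first}, Theorem \ref{stokes}(1) and \eqref{second} give
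$$I(\vol)=\pm I(d\eta)=\pm I'(\iota\eta)=\pm I'(\Sigma^\sharp).$$
This contradicts parts (3) and (4) of Theorem \ref{stokes}.
\end{proof}

\begin{cor}\label{closed}
Let $n\geq5$ and let $p>n^5$ be a prime. Essential $n$-fold Massey products modulo $p$ exist over a field containing $\C$ whose absolute Galois group is a pro-$p$ group, and over a finitely generated extension of $\Q$.
\end{cor}

\begin{proof}
For the first assertion, take the fixed field of a Sylow $p$-subgroup of $G_F$. A $U$-torsor over it with superdiagonal $(\chi_1,\dots,\chi_n)$ would descend to a finite extension of $F$ of degree prime to $p$. For the second, descend the $\bar U$-torsor of Proposition \ref{variety} to a subfield of $F$ which is finitely generated over $\Q$. The product is defined over this subfield. It cannot contain zero there, since it does not contain zero over $F$.
\end{proof}

\section{The case $n=5$}\label{S7}

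For $n=5$, Proposition \ref{goodforms}(3) is not available in the proof of \eqref{second}, because $j=4$. We examine the last sum in \eqref{key} directly instead.

\begin{prop}
Assume $(*)$. Then \eqref{second} also holds for $n=5$.
\end{prop}

\begin{proof}
Put $\zeta=(E_{23}\wedge E_{34}\wedge E_{25}\wedge E_{56})^\sharp$ and $\eta=x_{24}\wedge\zeta$. Then $\iota\eta=0$, and by \eqref{deta} and \eqref{letter},
$$d\eta=\Sigma^\sharp-x_{24}\wedge(E_{24}\wedge\Sigma)^\sharp .$$
So we have to show that $I'(d\eta)=0$. We have $\eta_J=0$ for $|J|\geq2$. Let $t$ be ordinary, put $g=g^{\{t\}}$, and let $N$ be the constant matrix $N^g_t$. Then $\eta^g_{\{t\}}=N_{24}\,\zeta(\theta^g)$. By \eqref{key}, it is enough to prove that $\zeta(\theta^g)$ is exact on $K_t$ whenever $N_{24}\neq0$.

The $\fg$-component of $\theta^g$ is flat, and it takes values in the subalgebra $\fh\supset\fg^2$ defined by the three equations \eqref{three}. It therefore suffices to show that $\zeta|_\fh$ is exact in $\Lambda\fh^*$.

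If $N_{35}=0$, then $a_4=0$ on $\fh$. Since $a_4$ divides $\zeta$, we get $\zeta|_\fh=0$. If $N_{35}\neq0$, the three equations are independent, so $\dim\fh=e-3$. Let $\vol_\fh$ be a volume form on $\fh$. As $\zeta$ has degree $e-4$ and $\iota_{E_{25}}\zeta=0$, the restriction $\zeta|_\fh$ is a scalar multiple of $\iota_{E_{25}}\vol_\fh$. The element $Y=N_{24}E_{23}+N_{35}E_{45}$ lies in $\fh$ and satisfies $[Y,E_{24}]=-N_{35}E_{25}$. By \eqref{cartan} for $\fh$, the form $\iota_{E_{25}}\vol_\fh$ is exact.
\end{proof}

\begin{thebibliography}{MTT}

\bibitem[Bot]{Bot} R. Bott, \emph{Lectures on characteristic classes and foliations}, in: Lectures on Algebraic and Differential Topology, Lecture Notes in Math. 279, Springer, 1972, 1--94.

\bibitem[Car]{Car} H. Cartan, \emph{Th\'eories cohomologiques}, Invent. Math. 35 (1976), 261--271.

\bibitem[CP]{CP} B. Cenkl and R. Porter, \emph{de Rham theorem with cubical forms}, Pacific J. Math. 112 (1984), 35--48.

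\bibitem[Dup]{Dup} J. L. Dupont, \emph{Simplicial de Rham cohomology and characteristic classes of flat bundles}, Topology 15 (1976), 233--245.

\bibitem[Dwy]{Dwy} W. G. Dwyer, \emph{Homology, Massey products and maps between groups}, J. Pure Appl. Algebra 6 (1975), 177--190.

\bibitem[EM]{EM} I. Efrat and E. Matzri, \emph{Triple Massey products and absolute Galois groups}, J. Eur. Math. Soc. 19 (2017), 3629--3640.

\bibitem[GM]{GM} M. Goresky and R. MacPherson, \emph{Stratified Morse Theory}, Springer, 1988.

\bibitem[HaW]{HaW} Y. Harpaz and O. Wittenberg, \emph{The Massey vanishing conjecture for number fields}, Duke Math. J. 172 (2023), 1--41.

\bibitem[HW]{HW} M. J. Hopkins and K. G. Wickelgren, \emph{Splitting varieties for triple Massey products}, J. Pure Appl. Algebra 219 (2015), 1304--1319.

\bibitem[Kos]{Kos} B. Kostant, \emph{Lie algebra cohomology and the generalized Borel--Weil theorem}, Ann. of Math. 74 (1961), 329--387.

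\bibitem[Ma1]{Mat1} E. Matzri, \emph{Triple Massey products in Galois cohomology}, arXiv:1411.4146.

\bibitem[Ma2]{Mat2} E. Matzri, \emph{Triple Massey products with weights in Galois cohomology}, arXiv:1609.07927.

\bibitem[MS1]{MS1} A. Merkurjev and F. Scavia, \emph{The Massey Vanishing Conjecture for fourfold Massey products modulo $2$}, arXiv:2301.09290.

\bibitem[MS2]{MS2} A. Merkurjev and F. Scavia, \emph{Non-formality of Galois cohomology modulo all primes}, arXiv:2309.17004.

\bibitem[MT1]{MT1} J. Min\'a\v{c} and N. D. T\^an, \emph{Triple Massey products and Galois theory}, J. Eur. Math. Soc. 19 (2017), 255--284.

\bibitem[MT2]{MT2} J. Min\'a\v{c} and N. D. T\^an, \emph{Triple Massey products vanish over all fields}, J. Lond. Math. Soc. 94 (2016), 909--932.

\bibitem[MTT]{MTT} J. Min\'a\v{c}, N. D. T\^an and N. X. Tho, \emph{Counterexamples to the Massey Vanishing Conjecture for odd primes}, arXiv:2612.45703.

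\bibitem[Pst]{Pst} P. Pstragowski, \emph{The Elementary Type Conjecture is true}, arXiv:2612.34634.

\bibitem[Qua]{Qua} C. Quadrelli, \emph{Massey products in Galois cohomology and the Elementary Type Conjecture}, arXiv:2203.16232.

\end{thebibliography}

\end{document}
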